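\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\Nn}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Absence of first-order transitions in the two-dimensional electron gas and in Riesz jellium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider classical and quantum jellium in dimension $d\ge2$ with repulsion $|x|^{-s}$, $d-1\le s<d$. The case $d=2$, $s=1$ is the two-dimensional electron gas. Jamei, Kivelson and Spivak predicted in 2005 that this system has no first-order transition as the density varies, and hence that the Wigner crystal cannot melt through one. We prove that the free energy is continuously differentiable in the density at every temperature, including zero temperature in the quantum case. No assumption is made on the nature of the phases. In particular the kinetic energy of the two-dimensional electron gas is continuous in the density, and the classical gases have no latent heat. The proof has a parallel in the tangent-line treatment of local densities that Daneri and Runa used for stripes with a volume constraint.
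\end{abstract}

\section{Introduction}

Let $d\ge2$, $d-1\le s<d$, $\rho>0$, and let $\Omega\subset\R^d$ be a cube of volume $N/\rho$. We study the Hamiltonian
\begin{equation}\label{eq:H}
H_N=-\sum_{j=1}^N\Delta_j+\sum_{j<k}\frac1{|x_j-x_k|^s}-\sum_{j=1}^N\int_\Omega\frac{\rho\dd y}{|x_j-y|^s}+\frac12\iint_{\Omega^2}\frac{\rho^2\dd x\dd y}{|x-y|^s}.
\end{equation}
In the \emph{quantum} case the particles are fermions or bosons with finitely many spin states and Dirichlet boundary conditions. At temperature $\theta>0$ the free energy is $F_N=-\theta\log\operatorname{Tr}e^{-H_N/\theta}$, and at $\theta=0$ it is the ground state energy. In the \emph{classical} case the Laplacians are dropped, $\theta>0$, and $F_N=-\theta\log\frac1{N!}\int_{\Omega^N}e^{-H_N/\theta}$.

It is convenient to rescale to unit density and to let the number of particles vary. For a state $\Gamma$ in $\Lambda=\Lambda_\ell=[-\ell/2,\ell/2]^d$, let $T$ be its kinetic energy (zero in the classical case), $V$ its potential energy with background $1_\Lambda$, and $S$ its entropy. Put
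\begin{equation}\label{eq:F}
\F_\rho(\Gamma)=\rho^{2/d}T+\rho^{s/d}V-\theta S,\qquad
P_\rho(\Gamma)=\rho\,\partial_\rho\F_\rho(\Gamma)=\frac{2\rho^{2/d}T+s\rho^{s/d}V}{d}.
\end{equation}
By the Gibbs principle, $F_N$ is the minimum of $\F_\rho$ over $N$-particle states in the cube of volume $N$, plus $\theta N\log\rho$ in the classical case. Up to normalization, $P_\rho$ is the virial pressure.

We first need the thermodynamic limit.

\begin{theorem}\label{thm:limit}
The limit $\varphi(\rho)=\lim_{\ell\to\infty}\ell^{-d}\inf_\Gamma\F_\rho(\Gamma)$ exists. It is unchanged if the infimum is restricted to states with exactly $\lfloor\ell^d\rfloor$ particles.
\end{theorem}

Thus the free energy per volume $f(\rho,\theta)=\lim_N\rho F_N/N$ equals $\rho\varphi(\rho)$, plus $\theta\rho\log\rho$ in the classical case. The background forbids macroscopic phase separation, so $f$ need not be convex in $\rho$. A first-order transition would appear as a corner of $f$, at which two states have the same free energy and different pressures. General concavity arguments show only that there are at most countably many corners. We prove that there are none.

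\begin{theorem}\label{thm:main}
Fix $\theta$ and a compact interval $\mathcal I\subset(0,\infty)$. There is a constant $C$ with the following properties.
\begin{enumerate}
\item[(i)] Let $\rho\in\mathcal I$ and $0<\delta\le1/2$. If $\Gamma_+,\Gamma_-$ are states in $\Lambda_\ell$, given along a sequence $\ell\to\infty$, and $\limsup\ell^{-d}\F_\rho(\Gamma_\pm)\le\varphi(\rho)+\delta$, then
\[
\limsup\ \ell^{-d}\,|P_\rho(\Gamma_+)-P_\rho(\Gamma_-)|\le\frac{C}{\sqrt{\log(1/\delta)}}.
\]
\item[(ii)] The function $f(\cdot,\theta)$ is of class $C^1$ on $(0,\infty)$. For $\rho,\rho'\in\mathcal I$ with $0<|\rho-\rho'|\le1/2$,
\[
|\partial_\rho f(\rho,\theta)-\partial_\rho f(\rho',\theta)|\le\frac{C}{\sqrt{\log(1/|\rho-\rho'|)}}.
\]
Moreover $\ell^{-d}P_\rho(\Gamma)\to\rho\varphi'(\rho)$ whenever $\ell^{-d}\F_\rho(\Gamma)\to\varphi(\rho)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
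In the quantum case with $\theta=0$ and $s\neq2$, and in particular for the two-dimensional electron gas, the kinetic and potential energies per particle of any sequence of ground states converge to continuous functions of $\rho$. In the classical case $f$ is also $C^1$ in $\theta$, and the mean energy per particle of the Gibbs state converges to a continuous function of $\theta$.
\end{corollary}

\subsection{Scientific context}

The two-dimensional electron gas is believed to be a liquid at high density and a Wigner crystal at low density. Monte Carlo studies locate the transition where the energies of two trial phases cross \cite{TC,DN}. Spivak and Kivelson \cite{SK} argued that dipolar forces replace a first-order transition in the plane by intermediate ``microemulsion'' phases. Jamei, Kivelson and Spivak \cite{JKS} reached the same conclusion for the unscreened $1/|x|$ interaction. Their argument starts from a macroscopic free energy for two phases with given surface tension and compressibilities. It shows that a transfer of charge across the interfaces gains a logarithmically divergent energy per unit length. This mechanism is theirs. Our contribution is to derive the conclusion from \eqref{eq:H}, where neither a surface tension nor any decay of correlations is known.

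The closest rigorous work we know is by Biskup, Chayes and Kivelson \cite{BCK}. They exclude spontaneous magnetization for Ising ferromagnets with a summable repulsive tail, $d<s\le d+1$. There the competing states have different densities and it is enough to juxtapose them. In jellium the tail is not summable and both states have the density of the background, so juxtaposition gains nothing. We are not aware of an earlier proof of differentiability at all densities for jellium in dimension $d\ge2$. In one dimension, displacement convexity gives uniqueness of the equilibrium state of the log-gas \cite{EHL}. The thermodynamic limit goes back to Lieb and Narnhofer \cite{LN} for Coulomb forces. For classical Riesz gases see \cite{LS} and the survey \cite{Le22}. We prove Theorem~\ref{thm:limit} in order to cover all cases at once, by methods close to those of \cite{Gr,LLS}.

Stripes have been identified as exact minimizers for several models with competing interactions \cite{GS,DR19,Re}, and under a volume constraint in \cite{DR21}. Here they serve only as competitors. We do not prove that an intermediate phase is striped, nor that a Wigner crystal exists, and we do not exclude continuous transitions. The three-dimensional Coulomb gas lies outside our range of exponents, and \cite{JKS} does not predict the same conclusion for it.

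\subsection{General strategy}

In \cite{DR21} a global constraint fails to control the densities on the pieces of a partition. Daneri and Runa let these densities vary, estimate the effect by a tangent line to the optimal energy as a function of the density, and compare the result with an interface error of order $1/L$, where $L$ is the scale of the partition. A similar comparison appears here in an upper bound. If $\varphi$ had a corner, two tangent lines would be available. We cut the corresponding states into alternating stripes of width about $L$, expand one state and compress the other. If $\Delta P$ is the difference of the pressures per volume and $\eps$ is the amplitude of the deformation, the free energy per volume changes by at most
\[
-c\,|\eps\,\Delta P|\,\frac{\log L}L+C\eps^2\,\frac{\log L}L+\frac CL .
\]
This is negative for suitable $\eps$ and large $L$, unless $\Delta P=0$.

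The difficulty is to obtain the last term for states about which only an energy bound is known. We take stripes with random direction and approximately exponential widths. The interaction lost in the cutting is then positive definite, as in the localization inequalities of Conlon, Lieb and Yau \cite{CLY} and Graf and Schenker \cite{GSch}. A random dilation makes the other errors smooth enough to be controlled by the energy. Deformation by a transport map is a familiar tool for Coulomb gases, see e.g.\ \cite{LS18}.

\section{Notation and preliminary results}

We write $\alpha=d-s\in(0,1]$ and $K(z)=|z|^{-s}$; note that $s\ge1$. Radial functions are identified with their profiles. The constants $c,C>0$ depend only on $d$, $s$, $\theta$, $\mathcal I$ and the type of particles, while $C_L$ may also depend on $L$. The symbol $o(\cdot)$ refers to large cubes with the other parameters fixed. We use $\la\cdot\ra$ for the expectation over particle positions in a state and $\E$ for the expectation over auxiliary randomness.

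A \emph{background} in $\Lambda$ is a function $0\le b\le2$ vanishing outside $\Lambda$. Unless otherwise stated $b=1_\Lambda$. The charge of a configuration $\{x_j\}$ is $\eta=\sum_j\delta_{x_j}-b$. For a kernel $k$ put
\[
I_k(\eta)=\iint_{x\ne y}k(x-y)\dd\eta(x)\dd\eta(y),\qquad I_k(\eta,\eta')=\iint k(x-y)\dd\eta(x)\dd\eta'(y).
\]
The potential energy is $V=\frac12\la I_K(\eta)\ra$. For a function $g$ we write $D(g)=I_K(g)=c\int|p|^{-\alpha}|\hat g(p)|^2\dd p$. By H\"older's inequality,
\begin{equation}\label{eq:div}
D(g)\le C\|g\|_2^{2-\alpha}\|w\|_2^\alpha\qquad\text{if } g=\operatorname{div}w.
\end{equation}

The function $\omega_R(z)=(1-|z|/R)_+^d$ is positive definite on $\R^d$ \cite{As}. We set $\|\eta\|_R^2=I_{\omega_R}(\eta,\eta)$. If $k$ is radial, smooth away from $0$, and $k^{(j)}(R)=O(R^{-s-j})$ at infinity for $j\le d+1$, Taylor's formula gives
\begin{equation}\label{eq:dec}
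k=\int_0^\infty g_k(R)\,\omega_R\,\frac{\mathrm dR}R,\qquad g_k(R)=\frac{(-R)^{d+1}}{d!}k^{(d+1)}(R).
\end{equation}
This is a decomposition of Fefferman--de la Llave type \cite{FL,HS}. In particular $g_K=c_0R^{-s}$ with $c_0>0$.

Throughout, $r$ is a random number with a fixed smooth density supported in $[1,2]$. If $m(R)=\E\,m_0(R/r)$, a change of variables moves all derivatives onto that density, so that
\begin{equation}\label{eq:dil}
R^j|m^{(j)}(R)|\le C\sup_{[R/2,R]}|m_0|,\qquad j\le d+1.
\end{equation}
We also fix a smooth radial cutoff $0\le\zeta\le1$ with $\zeta=0$ for $|z|\le1$ and $\zeta=1$ for $|z|\ge2$.

A quantum state is a density matrix on Fock space commuting with the particle number $N$, and $S$ is its von Neumann entropy. A classical state is a family of symmetric densities $p_N$ with $\sum_N\frac1{N!}\int p_N=1$, and $S=-\sum_N\frac1{N!}\int p_N\log p_N$. We consider only states for which the terms of \eqref{eq:F} are finite. The following facts are standard; for Fock space localization see \cite{HLS,Le11}.

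\begin{enumerate}
\item[(S1)] For a Lipschitz function $0\le\chi\le1$ there is a localized state $\Gamma_\chi$. Its one- and two-point densities are those obtained by keeping each particle independently with probability $\chi^2(x_j)$, and in the classical case this is its definition. In the quantum case its one-particle density matrix is that of $\Gamma$ multiplied by $\chi$ on both sides. If $\sum_i\chi_i^2=1$, then $S(\Gamma)\le\sum_iS(\Gamma_{\chi_i})$.
\item[(S2)] States in disjoint regions have a product state. In it $T$ and $S$ are additive and the regions are independent. A diffeomorphism $\Phi$ acts on quantum states through the unitary $\psi\mapsto(\psi/\sqrt{\det\nabla\Phi})\circ\Phi^{-1}$ and preserves $S$. It acts on classical states by moving the particles, and adds $\la\sum_j\log\det\nabla\Phi(x_j)\ra$ to $S$.
\item[(S3)] The entropy is concave. It is the average of the entropies conditioned on $N$, plus the entropy of the law of $N$. For an $N'$-particle state, the entropy of the normalized $N$-particle marginal is a concave function of $N\le N'$ vanishing at $0$, by strong subadditivity \cite{LR}.
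\item[(S4)] By the Gibbs principle for the ideal gas, for $a>0$ and $A\ge1$,
\[
S\le aT+A\la N\ra+C(1+a^{-d/2})e^{-A}|\Lambda|.
\]
\end{enumerate}

\section{The one-dimensional problem}

In this section we construct the stripes and their deformation on a line. Let $L\ge4$, and let $(\xi_j)_{j\in\mathbb Z}$ be the stationary symmetric Markov chain on $\{\pm1\}$ that flips with probability $(1-e^{-1/L})/2$ at each step. Set $\xi(t)=\xi_{\lfloor t+\tau\rfloor}$, with $\tau$ uniform in $[0,1]$. This process is stationary and its law is invariant under $\xi\mapsto-\xi$. Its jumps are at mutual distance at least $1$ and have intensity at most $1/(2L)$.

The covariance $h(t)=\E\,\xi(0)\xi(t)$ is the piecewise linear interpolation of $e^{-|j|/L}$. Hence
\begin{equation}\label{eq:h}
|h(t)-e^{-|t|/L}|\le\frac1L,\qquad
\hat h(p)=\frac{4\sin^2(p/2)}{p^2}\cdot\frac{1-e^{-2/L}}{(1-e^{-1/L})^2+4e^{-1/L}\sin^2(p/2)}.
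\end{equation}
It follows that $0\le\hat h(p)\le C/(Lp^2)$ for all $p$, and that $\hat h(p)\ge c/(Lp^2)$ for $2/L\le|p|\le1$.

For a real parameter $\eps$ define the displacement
\[
u=\eps\,\psi*\xi,\qquad\psi(t)=\frac1\pi\Big(\frac t{1+t^2}-\frac t{L^2+t^2}\Big).
\]
Here $\widehat{\psi'}(p)=|p|\,a_L(p)$, where $a_L(p)=e^{-|p|}-e^{-L|p|}$.

\begin{lemma}\label{lem:u}
There is $\eps_0\in(0,1]$, independent of $L$, such that the following hold for $|\eps|\le\eps_0$.
\begin{enumerate}
\item[(i)] $|u|\le\log L$, $|u'|\le1/2$, $|u''|\le C$, and $\E|u'|^2+\E|u''|\le C/L$.
\item[(ii)] The function $\kappa(t)=\E\,\xi(0)u'(t)$ is even, $\kappa(0)=\eps\gamma_L$ with $c\frac{\log L}L\le\gamma_L\le C\frac{\log L}L$, and
\[
|\kappa(t)-\kappa(0)|\le\frac{C|\eps|}L\min\{\log(1+t^2),\log L\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|\psi\|_1=\frac2\pi\log L$ and $\|\psi'\|_1+\|\psi''\|_1\le C$, which gives the pointwise bounds. Next, $\E|u'|^2=\frac{\eps^2}{2\pi}\int p^2a_L^2\hat h\le C/L$. Since $u''=\eps\psi'*\xi'$, the bound on the intensity of jumps gives $\E|u''|\le C/L$. Finally
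\[
\kappa(t)=\frac\eps{2\pi}\int\cos(pt)\,|p|\,a_L(p)\,\hat h(p)\dd p .
\]
Part (ii) follows from the bounds on $\hat h$, the inequality $a_L\ge e^{-1}-e^{-2}$ on $[2/L,1]$, and the identities $\int_0^\infty a_L(p)\frac{\mathrm dp}p=\log L$ and $\int_0^\infty(1-\cos pt)e^{-p}\frac{\mathrm dp}p=\frac12\log(1+t^2)$.
\end{proof}

Quantum states must be cut smoothly, and the pieces must then be separated without losing charge. Fix a smooth $\chi_0:\R\to[0,1]$ with $\chi_0(t)^2+\chi_0(-t)^2=1$ and $\chi_0=0$ on $(-\infty,-\frac18]$. Fix also $v\in C_c^\infty(-\frac12,\frac12)$ with $0\le v\le\frac12$, $v'\ge-\frac12$ and $v(-\frac18)=\frac14$. If $\xi$ jumps from $-\sigma$ to $\sigma$ at $t_0$, put, for $|t-t_0|<\frac12$,
\begin{align*}
\chi_\sigma(t)&=\chi_0(t-t_0),&\Psi_\sigma(t)&=t+v(t-t_0),\\
\chi_{-\sigma}(t)&=\chi_0(t_0-t),&\Psi_{-\sigma}(t)&=t-v(t_0-t).
\end{align*}
Let $J$ be the union of these disjoint unit intervals. A given point lies in $J$ with probability at most $1/(2L)$. Outside $J$ put $\chi_\sigma=1_{\{\xi=\sigma\}}$ and $\Psi_\sigma(t)=t$. Finally let
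\[
\Phi=\mathrm{id}+u,\qquad\Phi_\sigma=\Phi\circ\Psi_\sigma .
\]
Then $\chi_+^2+\chi_-^2=1$, and changing the sign of $\xi$ exchanges $\chi_+$ and $\chi_-$. The sets $\Psi_\pm(\operatorname{supp}\chi_\pm)$ are at distance at least $1/4$. Consequently
\begin{equation}\label{eq:Phi}
\begin{gathered}
c\le\Phi_\sigma'\le C,\qquad|\Phi_\sigma''|+|\chi_\sigma'|\le C,\qquad|\Phi_\sigma(t)-t|\le1+\log L,\\
|\Phi_+(t)-\Phi_-(t')|\ge c(1+|t-t'|)\quad\text{if }\chi_+(t)\chi_-(t')\neq0 .
\end{gathered}
\end{equation}

The next lemma bounds the energy of the charge created by the deformation. Its logarithmic size is what requires $s\ge d-1$. Write $\|g\|_-^2=\int_\R|p|^{-\alpha}|\hat g|^2$, and denote push-forward of measures by $\#$.

\begin{lemma}\label{lem:charge}
For a bounded interval $I$ let $\beta_I=\sum_\sigma(\Phi_\sigma)_\#(\chi_\sigma^21_I)-1_I$. Then
\[
\E\|\beta_I\|_-^2\le C\,\frac{1+\eps^2\log L}L\,|I|+C_L(1+|I|)^{1/2}.
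\]
\end{lemma}

\begin{proof}
On functions of zero integral, $\|\cdot\|_-$ is equivalent to the dual of the Gagliardo seminorm of order $\alpha/2$. A bi-Lipschitz change of variables alters that seminorm by a bounded factor. Since $\beta_I=\Phi_\#g$ with
\[
g=\sum_\sigma(\Psi_\sigma)_\#(\chi_\sigma^21_I)-\Phi'1_{\Phi^{-1}(I)},
\]
it is enough to estimate $\|g\|_-$. Let $\zeta_I$ equal $1$ on $I$ and decrease linearly to $0$ within distance $1$ of $I$. We split $g=g_1+g_2+g_3$, where
\[
g_1=\sum_\sigma(\Psi_\sigma)_\#(\chi_\sigma^21_I)-1_I,\qquad g_2=-(\zeta_Iu)',\qquad g_3=1_I-\Phi'1_{\Phi^{-1}(I)}+(\zeta_Iu)'.
\]

The function $g_1$ is bounded, is supported in the intervals of $J$ that meet $I$, and has zero integral on each of them. By the one-dimensional form of \eqref{eq:div}, $\E\|g_1\|_-^2\le C(1+|I|/L)$.

A primitive of $g_3$ is $|I\cap(-\infty,t)|-|I\cap(-\infty,\Phi(t))|+\zeta_I(t)u(t)$. It vanishes at distance more than $1+\log L$ from $\partial I$, and it is bounded by $C_L$ together with its derivative. Hence $\|g_3\|_-^2\le C_L$.

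The spectral density of $u$ is $\eps^2a_L^2\hat h$. Using $|p|^{2-\alpha}\le4|p'|^{2-\alpha}+4|p-p'|^{2-\alpha}$ in the convolution that gives $\E|\widehat{\zeta_Iu}(p)|^2$, we obtain
\[
\E\|g_2\|_-^2\le C\eps^2\|\zeta_I\|_2^2\int|p|^{2-\alpha}a_L^2\hat h\dd p+C\|\zeta_I'\|_-^2\,\E u^2 .
\]
The integral is at most $C\log L/L$ because $\alpha\le1$. Also $\|\zeta_I'\|_-^2\le C(1+|I|)^{\alpha/2}$ by \eqref{eq:div}. This proves the lemma.
\end{proof}

\section{Preliminary lemmas}

Let $\ell\ge2$. For a configuration in $\Lambda$ with background $b$, let $n_Q$ be the number of particles in the unit lattice cube $Q$, and put
\[
\Nn=|\Lambda|+\sum_Qn_Q^2+\sum_{\substack{j\neq k\\|x_j-x_k|\le2}}K(x_j-x_k)+\int_1^\infty\|\eta\|_R^2\,\frac{\mathrm dR}{R^{s+1}}.
\]
We call a radial kernel $k$ \emph{$\delta$-small} if $|k|\le\delta K$ for $|z|\le2$, and $|k^{(j)}(R)|\le\delta R^{-s-j}$ for $R>1$ and $j\le d+1$.

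\begin{lemma}\label{lem:kernels}
The following estimates hold for every configuration.
\begin{enumerate}
\item[(i)] $c\Nn-C|\Lambda|\le I_K(\eta)\le C\Nn$.
\item[(ii)] If $b'=b-g$ is another background, then
\[
|I_K(\eta+g)-I_K(\eta)|\le C\Nn^{1/2}\Big(D(g)+\sum_Q\sup_Qg^2\Big)^{1/2}+D(g).
\]
\item[(iii)] If $k$ is $\delta$-small, then $|I_k(\eta)|\le C\delta\Nn$. If in addition $|k|\le\delta$ for $|z|\le2$, then $|I_k(\eta,\eta')|\le C\delta(\Nn+\Nn')$ for any two configurations.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $K=K_<+K_>$, where the two terms collect the scales $R<1$ and $R>1$ in \eqref{eq:dec}. Both are positive definite. The kernel $K_<$ is nonnegative, integrable, supported in the unit ball, and at least $cK$ for $|z|\le1/2$. Thus
\[
I_K(\eta)=\sum_{j\ne k}K_<(x_j-x_k)+c_0\int_1^\infty\|\eta\|_R^2\frac{\mathrm dR}{R^{s+1}}+O(N+|\Lambda|).
\]
Subdividing each $Q$ into cubes of diameter at most $1/2$ shows that the first sum is at least $c\sum n_Q^2-CN$. The terms linear in $N$ are absorbed by $\sum n_Q^2$ and $|\Lambda|$. This gives (i).

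The difference in (ii) equals $2I_K(\eta,g)+D(g)$. We bound $I_{K_>}(\eta,g)$ by the Cauchy--Schwarz inequality for the form $I_{K_>}$. We bound $I_{K_<}(\eta,g)$ by $\sum_Q(n_Q+2)\sup_Q|K_<*g|$.

For (iii), the part $(1-\zeta)k$ is estimated by taking absolute values. The part $\zeta k$ vanishes near the origin, so the diagonal plays no role. Moreover $g_{\zeta k}$ vanishes for $R<1$ and is bounded by $C\delta R^{-s}$. We conclude by \eqref{eq:dec} and Cauchy--Schwarz at each scale.
\end{proof}

We shall use the following observation twice. Let $a$ be a bounded periodic function on $\R$ with mean $\bar a$, and suppose that the primitives of $a-\bar a$ have oscillation at most $C$. Then, on a cube made of period cells, $\prod_ia(x_i)-\bar a^d=\operatorname{div}w$ with $|w|\le C$ and $w=0$ outside the cube. To see this, replace the factors $a(x_i)$ by $\bar a$ one at a time.

\begin{lemma}\label{lem:apriori}
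For every background, $\F_\rho(\Gamma)\ge c(T+\la\Nn\ra)-C|\Lambda|$. For $b=1_\Lambda$ one has $\inf\F_\rho\le C|\Lambda|$. If $\F_\rho(\Gamma)\le C|\Lambda|$, then $T+\la\Nn\ra+\theta|S|\le C'|\Lambda|$, and for $b=1_\Lambda$ also
\begin{equation}\label{eq:neutral}
\big\la|\eta(\Lambda+z)|\big\ra\le C'\ell^{d-\alpha/4}\qquad\text{for all }z\in\R^d .
\end{equation}
\end{lemma}

We call states with $\F_\rho\le C|\Lambda|$ \emph{bounded}. By \eqref{eq:neutral} with $z=0$, they satisfy $\la N\ra=|\Lambda|+o(|\Lambda|)$.

\begin{proof}
The lower bound and the bounds on $T$, $\Nn$ and $\theta S$ follow from Lemma~\ref{lem:kernels}(i) and (S4).

For the upper bound, in the classical case take the Poisson process of intensity $1$. In the quantum case divide $\Lambda$ into $\lceil\ell\rceil^d$ equal cubes. Occupy each of them independently, with probability equal to its volume, by one particle in the lowest Dirichlet state. Then $T\le C|\Lambda|$ and $S\ge0$. If $g$ is the mean charge, $V\le D(g)/2\le C|\Lambda|$ by the observation above and \eqref{eq:div}.

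To prove \eqref{eq:neutral}, choose $R\in[\sqrt\ell,2\sqrt\ell]$ with $\la\|\eta\|_R^2\ra\le CR^s\ell^d$. Let $\phi=1_{\Lambda+z}*\omega_R/\int\omega_R$. By Cauchy--Schwarz, $|\int\phi\dd\eta|\le C\|\eta\|_R(\ell/R)^{d/2}$, which has expectation at most $C\ell^dR^{-\alpha/2}$. The function $\phi-1_{\Lambda+z}$ is supported within distance $R$ of $\partial(\Lambda+z)$. Its integral against $\eta$ is therefore at most $C(R\ell^{d-1}\Nn)^{1/2}$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $\varphi_*$ be the lower limit of $\ell^{-d}\inf\F_\rho$. Given a small $\delta>0$, it suffices to construct, for all large $\ell$, a state in $\Lambda_\ell$ with $N=\lfloor\ell^d\rfloor$ particles and $\F_\rho\le(\varphi_*+C\delta)\ell^d$.

\medskip\noindent\textbf{Step 1.} We construct a cell with almost flat density. Take states $\Gamma_0$ in cubes $\Lambda^0$ of side tending to infinity, with $\F_\rho(\Gamma_0)/|\Lambda^0|\to\varphi_*$. Let $\chi_L(x)=\prod_i\cos\vartheta(x_i)$, where $\vartheta(t)$ is even, equals $0$ for $|t|\le L/2-1$, equals $\pi/2$ for $|t|\ge L/2$, and is affine in between. For a uniform random rotation $O$, independent of $r$, put
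\[
\chi(x)=\chi_L(Ox/r),\qquad\nu=(rL)^d,\qquad m(z)=\E\,\nu^{-1}\!\int\chi^2(y)\chi^2(y+z)\dd y .
\]
Then $m=0$ for $|z|\ge2\sqrt dL$, and $0\le1-m\le C(1+|z|)/L$. By \eqref{eq:dil}, the coefficient of $\zeta K(1-m)$ in \eqref{eq:dec} is $O(R^{1-s}/L)$ for $R\le2\sqrt dL$, and it is positive for larger $R$. Therefore
\[
I_{Km}(\eta)\le I_K(\eta)+\frac CL\Nn+C\int_1^{2\sqrt dL}\frac RL\,\|\eta\|_R^2\frac{\mathrm dR}{R^{s+1}} .
\]
The sum of the last two terms over dyadic $L$ is at most $C\Nn$. So, given a large integer $j$, some $L\in\{2^j,\dots,2^{2j}\}$ satisfies $\la I_{Km}(\eta)\ra\le\la I_K(\eta)\ra+C|\Lambda^0|/j$.

Let $\Lambda^1$ be $\Lambda^0$ enlarged by $2\sqrt dL$ on each side. Localize $\Gamma_0$ with $\chi(\cdot-y)$, translate the result by $-y$, and average over $y\in\Lambda^1$. The resulting state $\Gamma^\chi$ has density $\lambda\chi^2$, where $\lambda=\la N\ra/|\Lambda^1|=1+o(1)$. Let $W$ be its expected pair energy $\la\sum_{i<k}K(x_i-x_k)\ra$. We claim that
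\begin{equation}\label{eq:cell}
\begin{gathered}
\frac{T(\Gamma^\chi)}\nu\le\frac{T(\Gamma_0)}{|\Lambda^0|}+\frac CL,\qquad
\frac{S(\Gamma^\chi)}\nu\ge\frac{S(\Gamma_0)}{|\Lambda^1|}-\frac{C\log L}L,\\
\E\,\frac{W-D(\lambda\chi^2)/2}\nu\le\frac{V(\Gamma_0)}{|\Lambda^0|}+\frac Cj+o(1),
\end{gathered}
\end{equation}
where the entropy bound is needed only for $\theta>0$.

The first bound follows by expanding $|\nabla(\chi\psi)|^2$. For the second, use concavity and group the translates of the cell into tilings. For each tiling apply (S1), adding the Lipschitz function $(1-\sum_i\chi_i^2)^{1/2}$ to the translates $\chi_i$. On average over the tilings, this remainder has $T+\la N\ra\le C|\Lambda^0|/L$. Its average entropy is then at most $C|\Lambda^0|\log L/L$, by (S4) with $a=1$ and $A=\log L$.

For the third bound put $A_L=\int Km$. Then $\E[D(\lambda\chi^2)/\nu]=\lambda^2A_L$ and $\E[W/\nu]=\la\sum_{i<k}(Km)(x_i-x_k)\ra/|\Lambda^1|$. Moreover
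\[
\tfrac12I_{Km}(\eta)\ge\sum_{i<k}(Km)(x_i-x_k)-A_LN+\tfrac12A_L|\Lambda^0|-o(|\Lambda^0|).
\]
Together with the choice of $L$, this proves \eqref{eq:cell}.

Take $j$ large and then $\Lambda^0$ large. For some $O$ and $r$ we have
\[
\rho^{2/d}T(\Gamma^\chi)+\rho^{s/d}\big(W-\tfrac12D(\lambda\chi^2)\big)-\theta S(\Gamma^\chi)\le(\varphi_*+\delta)\nu .
\]
We may also assume that $L^{-1/2}\le\delta$ and that $\lambda'=\lambda\nu^{-1}\int\chi^2$ is within $\delta$ of $1$. We fix this cell and rotate it to be parallel to the axes.

\medskip\noindent\textbf{Step 2.} Let $M=N^{1/2+1/(4d)}$. Let $\Lambda^2$ be the smallest cube tiled by cells for which $Z=\lambda'|\Lambda^2|\ge N+M$; then $Z/N\to1$. Put an independent copy of $\Gamma^\chi$ in each cell and use the background $b=\lambda'1_{\Lambda^2}$. The potential energy is the sum of $W-D(\lambda\chi^2)/2$ over the cells, plus $D(g)/2$, where $g$ is the mean charge. We have $\|g\|_2^2\le C|\Lambda^2|/L$. By the observation before Lemma~\ref{lem:apriori} and \eqref{eq:div}, $D(g)\le CL^{-1/2}|\Lambda^2|$. Thus $\F_\rho\le(\varphi_*+C\delta)|\Lambda^2|$.

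The number of particles has mean $Z$ and variance $O(N)$, so it is within $M$ of $Z$ with probability tending to $1$. Conditioning on it loses entropy $O(\log N)$, and every conditioned state has $\F_\rho\ge-C|\Lambda^2|$. Hence there is a state with $N'$ particles, $|N'-Z|\le M$, for which $\F_\rho\le(\varphi_*+C\delta)|\Lambda^2|$. Note that $N'\ge N$.

\medskip\noindent\textbf{Step 3.} Let $p=N/N'\to1$. Pass to the $N$-particle marginal and to the background $pb$. The new kinetic energy is $pT$. The new entropy is at least $pS$ by (S3). The new potential energy is at most $p^2V$, because $N(N-1)\le p^2N'(N'-1)$. By Lemma~\ref{lem:apriori}, $\F_\rho$ increases by at most $o(N)$.

Now dilate $\Lambda^2$ onto $\Lambda_\ell$. The ratio is $1+O(\delta)$, so $\F_\rho$ changes by $O(\delta N)$. The background becomes $(1+O(M/N))1_{\Lambda_\ell}$. Since $M^2\ell^{-s}=o(N)$, Lemma~\ref{lem:kernels}(ii) allows us to replace it by $1_{\Lambda_\ell}$ at cost $o(N)$.
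\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Setting the parameters}

Let $\Gamma_\pm$ be bounded states in $\Lambda=\Lambda_\ell$. Let $\eta_\pm$ be the charges of independent samples of their particle positions. We write $T_\pm$, $V_\pm$, $P_\pm$, $\Nn_\pm$ and $N_\pm$ for the corresponding quantities. We fix $L\ge4$ and $|\eps|\le\eps_0$, put $\gamma=\eps\gamma_L$, and let $\ell\to\infty$ with these parameters fixed. The difference between the two states at scales above $R_0\ge1$ is measured by
\[
Y(R_0)=\frac1{|\Lambda|}\int_{R_0}^\infty\big\la\|\eta_+-\eta_-\|_R^2\big\ra\,\frac{\mathrm dR}{R^{s+1}} .
\]

The theorem is a consequence of the following inequality.

\begin{proposition}\label{prop:main}
There is $C_1\ge1$ such that, for every $R_0\ge1$,
\begin{align*}
\varphi(\rho)\le{}&\frac{\F_\rho(\Gamma_+)+\F_\rho(\Gamma_-)}{2|\Lambda|}-\frac{\eps\gamma_L}2\,\frac{P_+-P_-}{|\Lambda|}-c\,Y(C_1L)\\
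&+\frac CL\Big(1+\eps^2\log L+|\eps|\log(2R_0)+|\eps|\,Y(R_0)^{1/2}\log L\Big)+o(1).
\end{align*}
\end{proposition}

\subsection{Decomposition of $\Lambda$}

Let $e$ be a uniform random unit vector, with $e$, $r$ and $\xi$ independent of each other and of the particles. We extend the objects of Section~3 to $\R^d$, keeping their names, by
\[
x\mapsto\chi_\sigma(t),\qquad x\mapsto x+r\big(\Phi_\sigma(t)-t\big)e,\qquad\text{where }t=x\cdot e/r .
\]
Primes continue to denote derivatives in $t$.

For $\sigma=\pm$, localize $\Gamma_\sigma$ with $\chi_\sigma$ and deform the result by $\Phi_\sigma$. By \eqref{eq:Phi} the two states so obtained live in disjoint regions. Let $\widetilde\Gamma$ be their product. It is a random state in the cube $\Lambda'$ of side $\ell+4(1+\log L)$. Until the end of Step~3 below, its energy is computed with the background $1_\Lambda$.

\subsection{Proof of Proposition~\ref{prop:main}}

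\noindent\textbf{Step 1.} We estimate the kinetic energy and the entropy. Let $U_\sigma$ be the unitary associated with $\Phi_\sigma$. By a change of variables and \eqref{eq:Phi}, for $\phi\in H^1_0(\Lambda)$,
\[
\int|\nabla U_\sigma(\chi_\sigma\phi)|^2\le\int\chi_\sigma^2\Big(|\nabla\phi|^2+\big((\Phi_\sigma')^{-2}-1\big)|\partial_e\phi|^2\Big)+C\int\big(|\chi_\sigma'|+|\Phi_\sigma''|\big)\big(|\nabla\phi|^2+|\phi|^2\big).
\]
We average first over $\xi$. By symmetry $\E\chi_\sigma^2=1/2$. Outside $J$ we have $\chi_\sigma^2=(1+\sigma\xi)/2$ and $\Phi_\sigma'=1+u'$. Lemma~\ref{lem:u} therefore gives
\[
\E\big(|\chi_\sigma'|+|\Phi_\sigma''|\big)\le\frac CL,\qquad\E\,\chi_\sigma^2\big((\Phi_\sigma')^{-2}-1\big)=-\sigma\gamma+O(1/L).
\]
Averaging over $e$ replaces $|\partial_e\phi|^2$ by $|\nabla\phi|^2/d$. Hence
\begin{equation}\label{eq:T}
\E\,T(\widetilde\Gamma)\le\frac{T_++T_-}2-\frac\gamma d(T_+-T_-)+\frac CL|\Lambda| .
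\end{equation}

By the symmetry $\xi\mapsto-\xi$ and (S1),
\[
\E\,S\big((\Gamma_\sigma)_{\chi_\sigma}\big)=\tfrac12\E\big[S\big((\Gamma_\sigma)_{\chi_+}\big)+S\big((\Gamma_\sigma)_{\chi_-}\big)\big]\ge\tfrac12S(\Gamma_\sigma).
\]
In the classical case the deformation adds
\[
\sum_\sigma\la N_\sigma\ra\,\E\,\chi_\sigma^2\log\Phi_\sigma'=\frac\gamma2\la N_+-N_-\ra+O(|\Lambda|/L),
\]
and $\la N_+-N_-\ra=o(|\Lambda|)$ by \eqref{eq:neutral}. So in both cases
\begin{equation}\label{eq:S}
\E\,S(\widetilde\Gamma)\ge\frac{S(\Gamma_+)+S(\Gamma_-)}2-\frac CL|\Lambda|-o(|\Lambda|).
\end{equation}

\medskip\noindent\textbf{Step 2.} We turn to the potential energy. It depends only on the one- and two-point densities, so by (S1) and (S2) it can be computed by independent thinning of the two samples. Write
\[
\sum_\sigma(\Phi_\sigma)_\#\big(\chi_\sigma^2(\eta_\sigma+1_\Lambda)\big)-1_\Lambda=\sum_\sigma(\Phi_\sigma)_\#(\chi_\sigma^2\eta_\sigma)+\beta,\qquad\beta=\sum_\sigma(\Phi_\sigma)_\#(\chi_\sigma^21_\Lambda)-1_\Lambda .
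\]
Expanding the energy and using stationarity, we find
\begin{equation}\label{eq:split}
\E\,V(\widetilde\Gamma)=\Big\la\frac12\sum_\sigma I_{k_{\sigma\sigma}}(\eta_\sigma)+I_{k_{+-}}(\eta_+,\eta_-)\Big\ra+\sum_\sigma\int G_\sigma(z)\la\eta_\sigma(\Lambda-z)\ra\dd z+\frac12\E\,D(\beta),
\end{equation}
where
\begin{align*}
k_{\sigma\sigma'}(z)&=\E\big[\chi_\sigma^2(0)\chi_{\sigma'}^2(z)K\big(\Phi_{\sigma'}(z)-\Phi_\sigma(0)\big)\big],\\
G_\sigma(z)&=\E\Big[\chi_\sigma^2(0)\sum_{\sigma'}\chi_{\sigma'}^2(z)\Big(K\big(\Phi_{\sigma'}(z)-\Phi_\sigma(0)\big)-K\big(z-\Phi_\sigma(0)\big)\Big)\Big].
\end{align*}
In this step we estimate the first term of \eqref{eq:split}.

Put $t=z\cdot e/r$ and $\varrho=(z\cdot e)^2/|z|^2$, so that $\E\varrho=1/d$. By \eqref{eq:Phi}, the random variable defining $k_{\sigma\sigma'}(z)$ is at most $CK(z)$. With probability at least $1-1/L$, neither $0$ nor $t$ belongs to $J$. On this event it equals
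\[
K(z)\,\frac{(1+\sigma\xi(0))(1+\sigma'\xi(t))}4\,\big(1-s\varrho\,w+O(w^2)\big),\qquad w=\frac{u(t)-u(0)}t .
\]
For fixed $e$ and $r$ we have $\E w^2\le\E|u'|^2\le C/L$. Oddness in $\xi$ gives $\E w=\E\,\xi(0)\xi(t)w=0$. Since $\kappa$ is even,
\[
\E\,\xi(0)w=\E\,\xi(t)w=\bar\kappa(t):=\frac1t\int_0^t\kappa .
\]
Using \eqref{eq:h}, we obtain
\begin{equation}\label{eq:kss}
k_{\sigma\sigma'}=K\,\E\Big[\frac{1+\sigma\sigma'e^{-|t|/L}}4-\frac{s(\sigma+\sigma')}4\,\varrho\,\bar\kappa(t)\Big]+Km_{\sigma\sigma'} .
\end{equation}
Before averaging over $r$, the error $m_{\sigma\sigma'}$ is a function of $|z|/r$ bounded by $C/L$. By \eqref{eq:dil}, the kernel $Km_{\sigma\sigma'}$ is $(C/L)$-small.

Define
\[
M=K\,\E\big[1-e^{-|t|/L}\big],\qquad B=\zeta K\,\E\big[\varrho\,(\bar\kappa(t)-\gamma)\big].
\]
The profile of $M$ is an average of functions $R^{1-s}\cdot(1-e^{-aR})/R$ with $a\ge0$. These are completely monotone because $s\ge1$. Hence $g_M\ge0$. The profile of $\E\,e^{-|t|/L}$ is a fixed function of $R/L$ tending to zero at infinity. So by \eqref{eq:dil} there is $C_1\ge1$ such that
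\[
g_M(R)\ge\frac{c_0}2R^{-s}\qquad\text{for }R\ge C_1L .
\]
Let $M_>=\int_1^\infty g_M\,\omega_R\dd R/R$. It coincides with $M$ for $|z|\ge1$. From $M\le K|z|/L$ we get $0\le M-M_>\le K/L$. Since $\omega_R(1/2)\ge2^{-d}$ for $R\ge1$, we also get $M_>\le M_>(0)\le2^dM(1/2)\le C/L$.

By \eqref{eq:kss} and Lemma~\ref{lem:u}(ii), the kernels
\[
k_{\sigma\sigma}-\Big(\frac K2-\frac{M_>}4-\frac{\sigma s\gamma}{2d}K-\frac{\sigma s}2B\Big)\qquad\text{and}\qquad k_{+-}-\frac{M_>}4
\]
are $(C/L)$-small. The second is in addition bounded by $C/L$ for $|z|\le2$. Indeed, by \eqref{eq:Phi} the random variable defining $k_{+-}(z)$ is bounded by $C$, and for $|z|\le2$ it vanishes unless $\xi$ jumps in $[-3,3]$. Lemma~\ref{lem:kernels}(iii) shows that these two kernels contribute $O(|\Lambda|/L)$ to \eqref{eq:split}.

The terms containing $M_>$ add up to
\[
-\frac18\int_1^\infty g_M(R)\,\|\eta_+-\eta_-\|_R^2\,\frac{\mathrm dR}R+\frac{M_>(0)}8(N_++N_-).
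\]
Their expectation is at most $(-c\,Y(C_1L)+C/L)|\Lambda|$.

As for $B$, we have $g_B=0$ for $R<1$. For $R\ge1$, Lemma~\ref{lem:u}(ii) and \eqref{eq:dil} give
\[
|g_B(R)|\le\frac{C|\eps|}L\,R^{-s}\min\{\log(2R),\log L\}.
\]
We split the integral in \eqref{eq:dec} at $R_0$, and above $R_0$ we use
\[
\big|\|\eta_+\|_R^2-\|\eta_-\|_R^2\big|\le\|\eta_+-\eta_-\|_R\,\|\eta_++\eta_-\|_R .
\]
By Cauchy--Schwarz,
\[
\big\la|I_B(\eta_+)-I_B(\eta_-)|\big\ra\le\frac{C|\eps|}L\Big(\log(2R_0)+Y(R_0)^{1/2}\log L\Big)|\Lambda| .
\]
Altogether, the first term of \eqref{eq:split} is at most
\begin{equation}\label{eq:V}
\frac{V_++V_-}2-\frac{s\gamma}{2d}(V_+-V_-)-c\,Y(C_1L)|\Lambda|+\frac CL\Big(1+|\eps|\log(2R_0)+|\eps|\,Y(R_0)^{1/2}\log L\Big)|\Lambda| .
\end{equation}

\medskip\noindent\textbf{Step 3.} We estimate the other two terms of \eqref{eq:split}. The displacements are bounded by $C_L$. Hence $\int_{|z|\le R}|G_\sigma|$ is finite, with a bound depending only on $R$ and $L$, and $|G_\sigma(z)|\le C_L|z|^{-s-1}$ for $|z|\ge C_L$. Only points with $|z|\le\sqrt d\,\ell$ contribute to the integral in \eqref{eq:split}. Since $s+1\ge d$, the bound \eqref{eq:neutral} shows that the second term is at most $C_L\ell^{d-\alpha/4}\log\ell=o(|\Lambda|)$.

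For the third term we slice in the direction $e$. The restriction of $\beta$ to a line parallel to $e$ is the dilation by $r$ of a function $\beta_I$ as in Lemma~\ref{lem:charge}, where $rI$ is the chord of $\Lambda$ on that line. Using $|p|^{-\alpha}\le|p\cdot e|^{-\alpha}$ and Plancherel's theorem in $e^\perp$, we get
\[
D(\beta)\le C\int_{e^\perp}\|\beta(y+\cdot\,e)\|_-^2\dd y .
\]
The chords have length at most $C\ell$, and the projection of $\Lambda$ has area at most $C\ell^{d-1}$. Lemma~\ref{lem:charge} gives
\begin{equation}\label{eq:beta}
\E\,D(\beta)\le C\,\frac{1+\eps^2\log L}L\,|\Lambda|+C_L\ell^{d-1/2}.
\end{equation}

In particular $\E\,V(\widetilde\Gamma)\le C|\Lambda|$ for large $\ell$. By Lemma~\ref{lem:kernels}(i) in the cube $\Lambda'$, the quantity $\Nn$ for $\widetilde\Gamma$ has expectation at most $C|\Lambda|$. The layer $\Lambda'\setminus\Lambda$ has thickness $C_L$ and $s\ge d-1$, so $K*1_{\Lambda'\setminus\Lambda}\le C_L\log\ell$. It follows that $D(1_{\Lambda'\setminus\Lambda})\le C_L\ell^{d-1}\log\ell$. By Lemma~\ref{lem:kernels}(ii), replacing the background $1_\Lambda$ by $1_{\Lambda'}$ changes $\E\,V(\widetilde\Gamma)$ by $o(|\Lambda|)$.

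With this background, Theorem~\ref{thm:limit} gives $\E\,\F_\rho(\widetilde\Gamma)\ge\varphi(\rho)|\Lambda|-o(|\Lambda|)$. We now add \eqref{eq:T}, \eqref{eq:S}, \eqref{eq:V} and \eqref{eq:beta} with the coefficients of \eqref{eq:F} and \eqref{eq:split}. The terms linear in $\gamma$ combine into
\[
-\frac\gamma d\rho^{2/d}(T_+-T_-)-\frac{s\gamma}{2d}\rho^{s/d}(V_+-V_-)=-\frac\gamma2(P_+-P_-).
\]
This proves the proposition.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

\noindent\textbf{Step 1.} We prove (i). The states $\Gamma_\pm$ are bounded, so $|P_\pm|\le C|\Lambda|$ and we may assume that $\delta$ is small. Set $L=1/\delta$.

Apply Proposition~\ref{prop:main} first with $\eps=0$ and with $\log L$ in place of $L$. For $R_0=C_1\log L$ this gives
\[
Y(R_0)\le C\Big(\delta+\frac1{\log L}\Big)+o(1)\le\frac C{\log L}+o(1).
\]
Apply it again with $L$ itself, with this $R_0$, and with $\eps=\pm(\log L)^{-1/2}$. The bracket in the proposition is then at most $C+o(1)$. Since both signs of $\eps$ are allowed,
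\[
\frac{\gamma_L}{2\sqrt{\log L}}\ \limsup\frac{|P_+-P_-|}{|\Lambda|}\le\delta+\frac CL\le\frac CL .
\]
As $\gamma_L\ge c\log L/L$, statement (i) follows.

\medskip\noindent\textbf{Step 2.} We prove (ii). For a bounded state, the first two derivatives of $\rho\mapsto\F_\rho(\Gamma)$ are at most $C|\Lambda|$ in absolute value on $\mathcal I$. In particular $\varphi$ is Lipschitz on $\mathcal I$.

Take any sequence of states with $\ell^{-d}\F_\rho(\Gamma)\to\varphi(\rho)$. Let $p$ be the limit of $\ell^{-d}P_\rho(\Gamma)/\rho$ along a subsequence. Given $\rho'\in\mathcal I$, take states $\Gamma'$ in the same cubes with $\ell^{-d}\F_{\rho'}(\Gamma')\to\varphi(\rho')$. Let $p'$ be the limit of $\ell^{-d}P_{\rho'}(\Gamma')/\rho'$ along a further subsequence. Put $\Delta=\rho'-\rho$. Using each sequence as a competitor at the other density, we obtain
\[
p'\Delta-C\Delta^2\le\varphi(\rho')-\varphi(\rho)\le p\Delta+C\Delta^2 .
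\]
Moreover $\limsup\ell^{-d}\F_\rho(\Gamma')\le\varphi(\rho)+C|\Delta|$, and $|P_\rho(\Gamma')/\rho-P_{\rho'}(\Gamma')/\rho'|\le C|\Delta|\ell^d$. Part (i) therefore yields
\[
|p-p'|\le C\big(\log(1/|\Delta|)\big)^{-1/2}
\]
for small $\Delta$. Hence $\varphi$ is differentiable at $\rho$ and $\varphi'(\rho)=p$. This identifies every subsequential limit of the pressure, so also $p'=\varphi'(\rho')$. The stated modulus of continuity follows for $\varphi'$, and thus for $\partial_\rho f$.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{thm:limit}, Theorem~\ref{thm:main}(ii) applies to the $N$-particle ground states and Gibbs states. At $\theta=0$ it gives
\[
\frac{\rho^{2/d}T+\rho^{s/d}V}N\to\varphi(\rho),\qquad\frac{2\rho^{2/d}T+s\rho^{s/d}V}N\to d\rho\,\varphi'(\rho).
\]
For $s\ne2$ these two relations determine the limits of $T/N$ and $V/N$, which are continuous in $\rho$.

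In the classical case we make the dependence on $\theta$ explicit. By \eqref{eq:F}, $\varphi(\rho,\theta)=\theta\,\varphi(\rho\theta^{-d/s},1)$, so $\varphi$ is $C^1$ in $(\rho,\theta)$. The mean energy per particle $\rho^{s/d}V/N$ converges to $\frac ds\rho\,\partial_\rho\varphi(\rho,\theta)$, which is continuous.
\end{proof}

\end{document}
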